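# Minimum Distance Re-weighting for Learning Mixtures from Logarithmic Batches

Claude

*Autonomous unpublished manuscript*

### Abstract

We consider a mixture of $k$ arbitrary distributions on an alphabet of size $p$, observed through batches of $m$ draws from one unknown component. We show that the mixture can be learned to transportation distance $\varepsilon$ in time $\mathrm{poly}(p,k,1/\varepsilon)$ as soon as $m\ge C\varepsilon^{-2}\log(k/\varepsilon)$. No separation, rank or minimum weight condition is needed. For $\varepsilon\ge k^{-O(1)}$, this batch size is optimal up to a constant among estimators that use polynomially many batches. Earlier assumption-free algorithms need batches of size at least $2k-1$ and have cost exponential in $k$. The same theorem covers mixed linear regression with isotropic, possibly heavy-tailed covariates, where the polynomial-time batch size drops from a power of $k$ to $\log k$. Our estimator averages batches with the exponential residual weights of minimum distance regression. The residual is learned from the data, as a list of matrix-valued tests found by ascent on a nuclear norm.

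Keywords: Mixture models, topic models, mixed linear regression, minimum distance estimation.

## 1 Introduction

Many data sets consist of small batches, each produced by one of $k$ unknown sources. A document is a batch of words on one topic, and a regression task is a batch of labeled examples that share a coefficient vector. Single observations only reveal the average of the sources, while very long batches can be analyzed one at a time. The basic question is how short the batches can be if the sources are to be learned in polynomial time.

For discrete sources, spectral methods use very short batches but need quantitative linear independence of the components [1, 11]. Rabani, Schulman and Swamy [20] treated linearly dependent components with batches of size $2k-1$. Li, Rabani, Schulman and Swamy [14] removed the remaining conditions by measuring error in transportation distance, and Fan and Li [8] improved the bounds. All three have cost exponential in $k$.

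For mixed linear regression, Kong et al. [12] and Jain et al. [10] obtain polynomial time provided that some batches have size about $\sqrt k$. Under further distributional assumptions, Kong et al. [13] reduce this to about $k^{1/r}$ at cost $k^{O(r)}$, so that logarithmic batches cost quasi-polynomial time. In both models, this work leaves open whether logarithmic batches suffice in polynomial time.

We prove that they do. We borrow our weights from the Minimum Distance Lasso of Lozano and Meinshausen [16]. Its loss gives an observation with residual $r$ a weight proportional to $\exp(-r^2/2c)$. We treat batches from other sources as the outliers and use the same weights. The obstacle is that no useful residual is available. Two documents of length $\log k$ typically share no word, whether or not they share a topic. We therefore learn the residual.

Our main result estimates the source of a new batch from $O(\varepsilon^{-2}\log(k/\varepsilon))$ of its observations. It yields an estimate of the whole mixture, and we give a matching lower bound on the batch size. To our knowledge this is the first polynomial-time algorithm for either model with batches of size $k^{o(1)}$ and no rank or Gaussian-type assumption.

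The closest techniques are the implicit moment methods of Li and Liu [15] and of Diakonikolas and Kane [6]. We borrow from them the use of differences of two samples, and the use of rank-$k$ moment matrices to compress features of logarithmic degree. Recent work gives polynomial-time algorithms for Gaussian location mixtures [7] and for positive ReLU networks [5, 22], and [22] also combines compression with Gaussian localization. Those problems have one Euclidean norm that controls both signal and noise. Discrete sources in total variation have none, since a word can be rare under one source and frequent under another. Our ascent argument needs no such norm.

Three further ingredients come from elsewhere. Matrix-valued tests extend the Scheffé tests of density estimation [4] in the manner of completely bounded maps [18]. The square root of a Gram matrix plays the role that it has in the "pretty good measurement" [9]. Residuals are computed with the truncated means of Catoni [3] and Minsker [17].

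Section 2 sets up the model and Section 3 defines the estimator. Section 4 states the guarantees, and Section 5 describes the algorithm. Proofs are in the Appendix.

## 2 Problem Formulation and Notation

There are $k$ distributions on $\mathbb R^p$, with means $\mu_j$ and mixing weights $\pi_j$. A batch $h=(X_1,\dots,X_m)$ is generated by drawing a label $J\sim\pi$ and then $m$ observations from component $J$. We write $E_j$ for expectation given $J=j$. The target is the mixing measure $\nu=\sum_j\pi_j\delta_{\mu_j}$.

The coordinates are partitioned into known groups $g$, and errors are measured in the norm
$$\|u\|=\sum_g\|u_g\|_2 .$$
Singleton groups give the $\ell_1$ norm, and a single group gives the $\ell_2$ norm. The transportation distance for this norm is $W_1$.

For matrices, $\|\cdot\|_{op}$, $\|\cdot\|_F$ and $\|\cdot\|_*$ are the operator, Frobenius and nuclear norms, and $|M|=(M^\top M)^{1/2}$. Running times refer to real arithmetic, with spectral decompositions as polynomial-time primitives.

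## 3 The Re-weighted Estimator

### 3.1 Minimum distance weights

Suppose that $r(h,h')$ measures the disagreement between two batches, using only their first $m_0$ observations. For a scaling parameter $c$, let
$$W(h,h')=\exp\big(-r(h,h')^2/2c\big).$$
Take reference batches $h_1,\dots,h_n$, and let $\tilde X_s$ be the last observation of $h_s$. We estimate the mean of the source of $h$ by
$$\hat\mu(h)=\frac{\sum_s W(h,h_s)\,\tilde X_s}{\sum_s W(h,h_s)}. \tag{1}$$
The normalized weights are those of the loss $-c\log\sum_s\exp(-r_s^2/2c)$ in [16], and (1) is the corresponding weighted least-squares step.

**Remarks.** The weights do not involve $\tilde X_s$, so they change the mixing proportions without distorting the components. Large $c$ pools all sources, and small $c$ retains only the nearest batch.

### 3.2 The geometry of the residual

Let $K=k^2$. A *test* is a linear map $A(u)=\sum_{b=1}^p u_bA_b$ into $K\times K$ matrices such that, for every group $g$,
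$$\sum_{b\in g}A_b^\top A_b\preceq I,\qquad \sum_{b\in g}A_bA_b^\top\preceq I. \tag{2}$$
By Cauchy–Schwarz, $\|A(u)\|_{op}\le\|u\|$. For a discrete alphabet, a test simply assigns a contraction to each word.

Let $\psi(x)=\mathrm{sign}(x)\log(1+|x|+x^2/2)$, applied to symmetric matrices through their eigenvalues. For $\lambda>0$ define
$$H_A(u)=\begin{pmatrix}0&A(u)\\A(u)^\top&0\end{pmatrix},\qquad S_A(h)=\frac1{m_0\lambda}\sum_{i\le m_0}\psi\big(\lambda H_A(X_i)\big).$$
A list $\mathcal T$ of tests defines the residual
$$r(h,h')=\max_{A\in\mathcal T}\|S_A(h)-S_A(h')\|_{op},$$
with $r=0$ for the empty list.

A diagonal test is a list of $K$ scalar tests. A general test may hold such a list in an unknown basis. We never need to find that basis, because the operator norm does not depend on it and its fluctuations cost only a factor $\sqrt{\log K}$.

## 4 Main Results

**Notation.** Fix $\varepsilon,\delta\in(0,1/2)$ and put $\rho=\varepsilon\delta/(100k)$, so that $\rho\le1/(400k)$. Set
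$$\lambda=\frac{\varepsilon}{80},\qquad c=\frac{2\lambda^2}{\log(1/\rho)},\qquad m_0=\Big\lceil\frac{120\log(1/\rho)}{\lambda^2}\Big\rceil,$$
$$B=\lceil32/\varepsilon^2\rceil,\qquad T=\lceil22\log_2(1/\rho)\rceil,\qquad N=\lceil15k^2\rho^{-8}\rceil .$$
We use batches of size $m\ge m_0+2(T+1)B$. This requirement is $O(\varepsilon^{-2}\log(k/\varepsilon\delta))$ and does not involve $p$.

For a pair of labels $\ell=(i,j)$, its *mass* is
$$w_\ell=\pi_i\pi_j\,E[W(h,h')\mid J=i,\ J'=j],$$
where $h$ and $h'$ are independent. The pair is *far* if $\|\mu_i-\mu_j\|\ge\varepsilon$. A test *detects* it if $\|A(\mu_i-\mu_j)\|_{op}\ge\varepsilon/5$. "Polynomial" always means polynomial in $p,k,1/\varepsilon,1/\delta$, with an absolute exponent.

**Assumptions.**

[A1] Batches are independent. Given its label, a batch consists of independent draws from that component.

[A2] For each $j$ there is a probability vector $(q_{j,g})_g$ such that $E_j\langle v,X\rangle^2\le\sum_g q_{j,g}\|v_g\|_2^2$ for all $v$.

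The vectors $q_j$ are unknown and may differ across components. Assumption [A2] implies $\|\mu_j\|\le1$ and $E_j\|X\|_2^2\le p$.

### 4.1 Weight Separation Property

Call a batch with label $j$ *regular* if $\|S_A(h)-H_A(\mu_j)\|_{op}\le\lambda$ for all $A\in\mathcal T$.

**Lemma 1** *Assume [A1] and [A2], and fix a list of at most $k^2N$ tests. Given its label, a batch is regular with probability at least $1-\rho^{45}$. Two regular batches with the same label have $W\ge\rho$. Every pair detected by a test in the list has mass less than $\rho^{44}$.*

See Appendix A for the proof.

### 4.2 Detection Property

**Lemma 2** *Assume [A1] and [A2], and fix the weight function $W$. Algorithm 1 outputs $N$ tests in polynomial time, and the following holds with probability at least $1-\delta/(2k^2)$. If some far pair has mass at least $\rho^4$, then one of the tests detects some pair of mass at least $\rho^{44}$.*

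See Appendix B for the proof.

**Remarks.** The detected pair need not be the far pair in the hypothesis. Any detected pair counts as progress, because Lemma 1 then keeps its mass below $\rho^{44}$ for good.

### 4.3 Consistency results

**Theorem 1** *Assume [A1] and [A2]. There is an absolute constant $C$ such that, for $m\ge C\varepsilon^{-2}\log(k/\varepsilon\delta)$, Algorithm 2 uses polynomial time and polynomially many batches, and has the following property. For a new batch $h$ with label $J$, with probability at least $1-\delta$, the estimate $\hat\mu(h)$ is within distance $\delta$ of*
$$\mathrm{conv}\{\mu_j:\|\mu_j-\mu_J\|<\varepsilon\}.$$

**Theorem 2** *Under the conditions of Theorem 1, with a larger $C$, a polynomial-time algorithm outputs a probability measure $\hat\nu$ with at most $k$ atoms such that, with probability at least $1-\delta$,*
$$W_1(\hat\nu,\nu)\le3\varepsilon+\delta .$$
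*If the means are known to be pairwise at least $\varepsilon$ apart, the bound improves to $W_1(\hat\nu,\nu)\le\delta$.*

Both theorems are proved in Appendix C.

**Examples.** DISCRETE DISTRIBUTIONS. Encode word $b$ as the basis vector $e_b$, and use singleton groups. Then $\mu_j$ is the $j$th distribution, and [A2] holds with $q_j=\mu_j$. The atoms of $\hat\nu$ are probability vectors, since they are averages of observations. Thus *every* mixture of $k$ discrete distributions can be learned to $\ell_1$ transportation distance $\varepsilon$, in time $\mathrm{poly}(p,k,1/\varepsilon)$, from batches of size $O(\varepsilon^{-2}\log(k/\varepsilon))$.

MIXED LINEAR REGRESSION. Under source $j$, let $y=\langle\beta_j,x\rangle+\xi$, where
$$E_j[xx^\top]=I,\qquad E_j[\xi x]=0,\qquad E_j[y^2\langle v,x\rangle^2]\le\sigma^2\|v\|_2^2\ \text{ for all }v .$$
The law of $(x,\xi)$ is otherwise arbitrary and may depend on $j$. With one group, $X=yx/\sigma$ satisfies [A2] and has mean $\beta_j/\sigma$. Suppose that the $\beta_j$ are pairwise at least $\Delta<\sigma/2$ apart. Then batches of size $O\big((\sigma/\Delta)^2\log(k\sigma/\Delta\delta)\big)$ suffice to recover $\sum_j\pi_j\delta_{\beta_j}$ to transportation distance $\sigma\delta$ in polynomial time.

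The last result shows that the batch size cannot be reduced. It parallels the lower bound of Regev and Vijayaraghavan [21] for Gaussian mixtures.

**Theorem 3** *Let $k\ge16$, $\varepsilon\le1/10$ and $\kappa\le1/6000$, and suppose that $m\le\kappa\varepsilon^{-2}\log k$. Consider mixtures of at most $k$ distributions, pairwise at least $\varepsilon$ apart in $\ell_1$, on an alphabet of size $4\lfloor\log_2k\rfloor$. An estimator that achieves $W_1(\hat\nu,\nu)<\varepsilon/2$ with probability $2/3$ on all of them needs at least*
$$\tfrac16\,k^{\frac1{20}\log\frac1{3000\kappa}}$$
*batches.*

See Appendix D for the proof. When $\varepsilon\ge k^{-O(1)}$, Theorems 2 and 3 together show that polynomial time and polynomial sample size become possible at the same batch size, $\Theta(\varepsilon^{-2}\log k)$.

## 5 Optimization

### 5.1 Nuclear norm ascent

Take two independent batches with labels $\ell=(i,j)$. Their first $m_0$ observations determine $W$. Cut the next $2(T+1)B$ positions into blocks of length $B$, and form the *views*
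$$Z_t=\frac1{\sqrt{2B}}\sum_{s\in\text{block }t}(X_s-X'_s).$$
Given $\ell$, the views are i.i.d., independent of $W$, and have mean $a_\ell=\sqrt{B/2}\,(\mu_i-\mu_j)$.

The algorithm maintains *features* $F_0,F_1,\ldots\in\mathbb R^K$, where $F_t$ is a function of $Z_1,\dots,Z_t$. They are stored through the recursion that defines them. Only those with $t\le T$ are ever evaluated. In the analysis, the sequence of views is extended indefinitely.

Put $\sqrt\gamma=\rho^4/(4k)$, $R=2\rho^{-11}$ and $\eta=\rho^9$.

---

**Algorithm 1** Finding tests

Start with $F_t=0$ for all $t$. Repeat Steps 1–4 a total of $N$ times, and output the $N$ tests from Step 3.

**Step 1**: Let $F_t^+=(\sqrt{1-\gamma}\,F_t,\ \sqrt\gamma\,1\{t=0\})\in\mathbb R^{K+1}$. Let $\bar F=\sum_{t\le T}F^+_t$ if this vector has Euclidean norm at most $R$, and $\bar F=0$ otherwise.

**Step 2**: Let $V=(1,Z_{T+1})\otimes\bar F$, and let $V'$ be the same function of the other $T+1$ views. Estimate $G=E[W\,VV'^\top]$ by a symmetrized average $\hat G$ over fresh pairs of batches. Let $\hat Y\hat Y^\top$ be a nearest positive semidefinite matrix of rank at most $K$, in Frobenius norm, where $\hat Y$ has $K$ columns. Split $\hat Y$ into blocks $\hat Y_0,\dots,\hat Y_p$ of $K+1$ rows each. Write $\hat Y_0=U|\hat Y_0|$ with $U^\top U=I$.

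**Step 3**: Over matrices $0\preceq Q\preceq I$ and tests $A$, maximize to within $\eta$ the trace of
$$\Phi(Q,A)=(I-Q)U^\top\hat Y_0+\tfrac12\sum_{b=1}^pQ^{1/2}A_bQ^{1/2}U^\top\hat Y_b .$$

**Step 4**: With $F^+_{-1}=0$, set
$$F_t\leftarrow(I-Q)U^\top F_t^++\tfrac12Q^{1/2}A(Z_t)Q^{1/2}U^\top F^+_{t-1}.$$

---

**Step 3 is a semidefinite program.** Put $C_b=Q^{1/2}A_bQ^{1/2}$, so that the objective is affine in $(Q,C)$. Let $C_g$ be the vertical stack of $(C_b)_{b\in g}$. The constraints become $0\preceq Q\preceq I$,
$$\begin{pmatrix}I\otimes Q&C_g\\C_g^\top&Q\end{pmatrix}\succeq0\quad\text{for all }g,$$
and the same inequalities for the stacks of the $C_b^\top$. Indeed, such a block matrix is positive semidefinite exactly when $C_g=(I\otimes Q^{1/2})\Gamma Q^{1/2}$ for a contraction $\Gamma$. A test satisfying both parts of (2) is recovered as $A_b=Q^{\dagger/2}C_bQ^{\dagger/2}$.

The feasible set is bounded and has the interior point $Q=I/2$, $C=0$. A feasible $\eta$-optimal point can therefore be found in time polynomial in $p$, $K$ and $\log(2+\|\hat Y\|_F/\eta)$.

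### 5.2 Iterative re-weighting

---

**Algorithm 2** Re-weighted estimation

**Step 1**: Start with the empty list $\mathcal T$.

**Step 2**: Repeat $k^2$ times: form $W$ from $\mathcal T$, run Algorithm 1, and append its output to $\mathcal T$.

**Step 3**: Draw $n=\lceil p^2\rho^{-10}\rceil$ fresh reference batches, and return the estimator (1).

---

## 6 Concluding Remarks

Exponential residual weights, applied to a learned matrix-valued residual, estimate arbitrary finite mixtures in polynomial time from batches of optimal logarithmic size. The exponent of the polynomial is large, and we make no claim of practical efficiency. The algorithms of [10, 12] use far fewer batches when some of them have size about $\sqrt k$, and [10] allows non-isotropic covariates. The exact trade-off between the size and the number of batches remains open.

# Appendix

## A Proof of Lemma 1

**Second moments of a test.** Fix $y\in\mathbb R^K$. Each coordinate of $A(X)y$ is linear in $X$, so [A2] and (2) give
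$$E_j\|A(X)y\|_2^2\le\sum_gq_{j,g}\sum_{b\in g}\|A_by\|_2^2\le\|y\|_2^2 . \tag{3}$$
The same bound holds for $A(X)^\top$. Hence $E_jH_A(X)^2\preceq I$.

**Minsker's inequality.** We use [17, Theorem 3.1] in the following form. If $H_1,\dots,H_n$ are i.i.d. symmetric $d\times d$ matrices with $\|EH_1^2\|_{op}\le1$, then for $\lambda,u>0$,
$$P\Big(\Big\|\frac1{n\lambda}\sum_i\psi(\lambda H_i)-EH_1\Big\|_{op}\ge u\Big)\le2d\,e^{-n\lambda u+n\lambda^2/2}.$$
Take $n=m_0$, $d=2K$ and $u=\lambda$. The list has at most $16k^4\rho^{-8}$ tests. A union bound shows that a batch is irregular with probability at most $64k^6\rho^{52}\le\rho^{45}$.

**Bounds on the weights.** Two regular batches with the same label have $r\le2\lambda$, so $W\ge\rho$. Two regular batches whose labels form a detected pair have $r\ge\varepsilon/5-2\lambda=14\lambda$, so $W\le\rho^{49}$. The mass of that pair is at most $\rho^{49}+2\rho^{45}<\rho^{44}$. □

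## B Proof of Lemma 2

**Preliminary facts.** We use three standard matrix inequalities.

- If $0\preceq G\preceq H$, then $G^{1/2}\preceq H^{1/2}$.
- For $G,H\succeq0$, we have $\|G^{1/2}-H^{1/2}\|_F^2\le\|G-H\|_*$ (Powers and Størmer [19]).
- For matrices of equal size, $\||M|-|M'|\|_F\le\sqrt2\,\|M-M'\|_F$ (Araki and Yamagami [2]).

Write $E_\ell$ for expectation given the pair of labels. Since $32/\varepsilon^2\le B\le33/\varepsilon^2$, the following hold:

- Every pair has $1+\|a_\ell\|/2\le5/\varepsilon$.
- A far pair has $\|a_\ell\|\ge4$.
- If $A$ does not detect $\ell$, then $\|A(a_\ell)\|_{op}\le1$.

By (3) and independence within a block, every test satisfies
$$E_\ell\|A(Z_t)y\|_2^2\le\|A(a_\ell)y\|_2^2+\|y\|_2^2 . \tag{4}$$
Finally, let $D_b$ be the $K\times K$ diagonal matrix whose $\ell$th entry is the $b$th coordinate of $a_\ell$.

**Step 1: Accuracy of the factorization.** Fix an iteration and condition on the earlier ones. Given $\ell$, the variables $W,V,V'$ are independent. Hence $G=YY^\top$, where column $\ell$ of $Y$ is $\sqrt{w_\ell}\,E_\ell V$. The block $Y_0$ has columns $\sqrt{w_\ell}\,E_\ell\bar F$, and $Y_b=Y_0D_b$ for $b\ge1$.

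Let $H=\hat Y\hat Y^\top$. Since $G$ is positive semidefinite of rank at most $K$, we have $\|H-G\|_F\le2\|\hat G-G\|_F$. The matrices $Y^\top\hat Y$ and $G^{1/2}H^{1/2}$ have the same nonzero singular values. Minimizing over orthogonal $O$ therefore gives
$$\min_O\|\hat Y-YO\|_F^2=\mathrm{tr}\,G+\mathrm{tr}\,H-2\|G^{1/2}H^{1/2}\|_*\le\|G^{1/2}-H^{1/2}\|_F^2\le2\sqrt{2K}\,\|\hat G-G\|_F .$$
The last step uses Powers–Størmer and $\mathrm{rank}(G-H)\le2K$.

We have $E_\ell\|V\|_2^2\le R^2(1+p+2B)$. With $n'$ pairs of batches, it follows that $E\|\hat G-G\|_F^2\le R^4(1+p+2B)^2/n'$. By Markov's inequality, a polynomial $n'$ ensures that, except with probability $\delta/(2k^2N)$, some orthogonal $O$ satisfies
$$\sum_{b=0}^p\|\hat Y_b-Y_0D_bO\|_*\le\eta/2,\qquad\text{where }D_0=I. \tag{5}$$
From now on assume that (5) holds in all $N$ iterations. Then $\|\hat Y\|_F$ is polynomially bounded. If it ever exceeds this bound, the algorithm can stop and return zero tests, so it always runs in polynomial time.

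**Goal.** Let $\mathcal H=\{\ell:w_\ell\ge\rho^{44}\}$, and let $\ell^\star$ be a far pair with $w_{\ell^\star}\ge\rho^4$. Suppose, for a contradiction, that no output test detects a pair in $\mathcal H$.

Define $x\in\mathbb R^K$ by $x_\ell=\sqrt{w_\ell}\,1\{\ell\in\mathcal H\}$, so that $\|x\|_2\le1$. Let $M$ be the matrix with columns $x_\ell\sum_{t\ge0}E_\ell F_t$. The sum is finite, since each iteration creates at most one new nonzero feature. Define $M^+$ from $F^+$ in the same way. We show that $\|M\|_*$ stays bounded and yet grows by a fixed amount in every iteration.

**Step 2: Upper-bounding $\|M\|_*$.** We claim that throughout the algorithm
$$\sum_t2^tE_\ell\|F_t\|_2^2\le1\quad\text{for all }\ell\in\mathcal H. \tag{6}$$
This holds at the start. It passes from $F$ to $F^+$, and then to $\tilde F_t=U^\top F_t^+$.

The block matrix $[(I-Q)^{1/2},\,Q^{1/2}]$ has operator norm one. The updated features therefore satisfy
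$$\|F_t\|_2^2\le\|(I-Q)^{1/2}\tilde F_t\|_2^2+\tfrac14\|A(Z_t)Q^{1/2}\tilde F_{t-1}\|_2^2 .$$
Given $\ell$, the view $Z_t$ is independent of $\tilde F_{t-1}$, and $\|A(a_\ell)\|_{op}\le1$ by our supposition. By (4), the last term has expectation at most $\frac12E_\ell\|Q^{1/2}\tilde F_{t-1}\|_2^2$. Multiplying by $2^t$ and summing gives
$$\sum_t2^tE_\ell\|F_t\|_2^2\le\sum_t2^tE_\ell\big(\|(I-Q)^{1/2}\tilde F_t\|_2^2+\|Q^{1/2}\tilde F_t\|_2^2\big)=\sum_t2^tE_\ell\|\tilde F_t\|_2^2\le1 .$$
This proves (6).

By Cauchy–Schwarz, any partial sum of the $F_t$, or of the $F_t^+$, has second moment at most $2$. The sum over $t>T$ has second moment at most $2^{-T}$. In particular $\|M\|_F\le\sqrt2$, and
$$\|M\|_*\le\sqrt2\,k. \tag{7}$$

**Step 3: Comparing the estimated and true updates.** Every column of $Y_0-M^+$ has Euclidean norm at most $2\rho^{11}$:

- For $\ell\in\mathcal H$, dropping the terms $t>T$ costs at most $2^{-T/2}\le\rho^{11}$, and the cut-off at $R$ costs at most $2/R=\rho^{11}$.
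- For $\ell\notin\mathcal H$, the column of $M^+$ is zero, and that of $Y_0$ has norm at most $\rho^{22}R=2\rho^{11}$.

For any feasible $(Q,A)$, the update in Algorithm 1 would replace $M$ by
$$M(Q,A)=(I-Q)U^\top M^++\tfrac12\sum_{b=1}^pQ^{1/2}A_bQ^{1/2}U^\top M^+D_b .$$
This operation multiplies column $\ell$ of $M^+$ by a matrix of norm at most $1+\|a_\ell\|/2\le5/\varepsilon$. The nuclear norm is at most the sum of the column norms. Using $Y_0$ in place of $M^+$ thus changes the result by at most $10k^2\rho^{11}/\varepsilon\le\eta/2$ in nuclear norm. Together with (5) and $\|A_b\|_{op}\le1$, this gives, for all feasible $(Q,A)$,
$$\|\Phi(Q,A)-M(Q,A)O\|_*\le\eta,\qquad\|\hat Y_0-M^+O\|_*\le\eta. \tag{8}$$

**Step 4: The far pair remains visible.** The matrix $M^+$ consists of $\sqrt{1-\gamma}\,M$ and the extra row $\sqrt\gamma\,x^\top$. By (7),
$$\|M^+\|_*\ge\|M\|_*-\sqrt2\,k\gamma . \tag{9}$$
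Moreover $(M^+)^\top M^+\succeq\gamma xx^\top$. Taking square roots gives $|M^+|\succeq\sqrt\gamma\,xx^\top/\|x\|_2$, and therefore
$$|M^+|_{\ell^\star\ell^\star}\ge\sqrt\gamma\,\rho^4 . \tag{10}$$

**Step 5: A feasible point with a definite gain.** Choose $\varphi\in\mathbb R^p$ with $\|\varphi_g\|_2\le1$ for all $g$ and $\langle\varphi,a_{\ell^\star}\rangle=\|a_{\ell^\star}\|$. Put
$$o=O^\top e_{\ell^\star},\qquad Q^\star=oo^\top,\qquad A_b^\star=\varphi_b\,oo^\top .$$
The pair $(Q^\star,A^\star)$ is feasible. Let $S=U^\top M^+O$. Since $Oo=e_{\ell^\star}$ is an eigenvector of every $D_b$,
$$\mathrm{tr}\big(M(Q^\star,A^\star)O\big)=\mathrm{tr}\,S+\big(\tfrac12\|a_{\ell^\star}\|-1\big)\,o^\top So . \tag{11}$$

By (8), $S$ is within $\eta$ of $U^\top\hat Y_0=|\hat Y_0|$ in nuclear norm. Hence
$$\mathrm{tr}\,S\ge\|\hat Y_0\|_*-\eta\ge\|M^+\|_*-2\eta .$$
By (8) and Araki–Yamagami, $|\hat Y_0|$ is within $\sqrt2\,\eta$ of $|M^+O|=O^\top|M^+|O$ in Frobenius norm. With (10), this gives
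$$o^\top So\ge\sqrt\gamma\,\rho^4-3\eta>0 .$$
As $\|a_{\ell^\star}\|\ge4$, the right side of (11) is at least $\|M^+\|_*+\sqrt\gamma\,\rho^4-5\eta$.

**Step 6: Conclusion.** Let $(Q,A)$ be the point chosen by the algorithm. Its $\eta$-optimality and two applications of (8) give
$$\|M(Q,A)\|_*\ge\mathrm{tr}\big(M(Q,A)O\big)\ge\mathrm{tr}\big(M(Q^\star,A^\star)O\big)-3\eta\ge\|M^+\|_*+\sqrt\gamma\,\rho^4-8\eta .$$
By (9), one iteration increases $\|M\|_*$ by at least
$$\sqrt\gamma\,\rho^4-\sqrt2\,k\gamma-8\eta\ \ge\ \frac{\rho^8}{k}\Big(\frac14-\frac{\sqrt2}{16}-\frac1{50}\Big)\ \ge\ \frac{\rho^8}{10k}.$$
After $N$ iterations $\|M\|_*\ge1.5k$, which contradicts (7). □

## C Proof of Theorem 1 and Theorem 2

**All far pairs become light.** With probability at least $1-\delta/2$, the conclusion of Lemma 2 holds in all $k^2$ rounds. Appending tests can only increase residuals, so masses never increase.

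Suppose that a far pair has mass at least $\rho^4$ at the end. It then had such mass in every round. By Lemmas 1 and 2, every round removed at least one pair from $\{\ell:w_\ell\ge\rho^{44}\}$. There are only $k^2$ pairs, so this set is empty at the end, a contradiction. We may thus fix a final list for which every far pair has mass less than $\rho^4$.

**The weighted mean.** Let $J_s$ be the label of $h_s$, and put $W_s=W(h,h_s)$. Define
$$\Sigma_0=\frac1n\sum_sW_s,\qquad \Sigma_1=\frac1n\sum_sW_s1\{(J,J_s)\text{ is far}\},\qquad\Sigma_2=\Big\|\frac1n\sum_sW_s(\tilde X_s-\mu_{J_s})\Big\| .$$
In (1), replace $\tilde X_s$ by $\mu_J$ when $(J,J_s)$ is far, and by $\mu_{J_s}$ otherwise. The result lies in the convex hull of Theorem 1. It differs from $\hat\mu(h)$ by at most $(2\Sigma_1+\Sigma_2)/\Sigma_0$. We bound the three quantities in turn.

- Except with probability $k\rho+\rho^{45}$, we have $\pi_J\ge\rho$ and $h$ is regular. Lemma 1 then gives $E[W_s\mid h,J]\ge\rho^2/2$. By Chebyshev's inequality, $\Sigma_0\ge\rho^2/4$ except with further probability $16/(n\rho^4)$.
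- We have $E\Sigma_1\le k^2\rho^4$. Hence $\Sigma_1\le\delta\rho^2/16$ except with probability $16k^2\rho^2/\delta$.
- Given the labels and weights, the vectors $\tilde X_s-\mu_{J_s}$ are independent and centered. Since $\|u\|\le\sqrt p\,\|u\|_2$, we get $E\Sigma_2\le p/\sqrt n\le\rho^5$. Hence $\Sigma_2\le\delta\rho^2/8$ except with probability $8\rho^3/\delta$.

These failure probabilities sum to less than $\delta/2$. Outside them, $(2\Sigma_1+\Sigma_2)/\Sigma_0\le\delta$. This proves Theorem 1.

**The mixing measure.** Let $n_1=\lceil16k/\delta^4\rceil$. Apply Theorem 1, with $\delta'=\delta/(2n_1)$ in place of $\delta$, to $n_1$ new batches. This changes the required batch size only by a constant factor. With probability at least $1-\delta/2$, each of the $n_1$ estimates is within $\tau$ of the mean of its own source. Here $\tau=\varepsilon+\delta'$ in general, and $\tau=\delta'$ in the separated case.

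Scan the estimates in order. Assign each one to an existing center within distance $2\tau$ if there is one, and otherwise make it a new center. Estimates with the same label are within $2\tau$ of each other, so there are at most $k$ centers. Let $\hat\nu$ give each center the fraction of estimates assigned to it.

If $\hat\pi$ is the empirical distribution of the $n_1$ labels, then
$$W_1(\hat\nu,\nu)\le3\tau+\|\hat\pi-\pi\|_1 ,$$
because the means have diameter at most $2$. Since $E\|\hat\pi-\pi\|_1\le\sqrt{k/n_1}\le\delta^2/4$, the last term exceeds $\delta/2$ with probability at most $\delta/2$. As $3\delta'\le\delta/2$, Theorem 2 follows. □

## D Proof of Theorem 3

**Two cosets of a code.** Let $d=2\lfloor\log_2k\rfloor\ge8$ and $t_0=\lceil d/20\rceil$. Then $t_0\ge(\log k)/10$, and at most $2^{0.29d}$ binary words have weight below $t_0$.

Draw a uniformly random binary matrix with $d/2+1$ rows and $d$ columns. Let $\mathcal C$ be the span of the first $d/2$ rows, and let $z$ be the last row. Consider two bad events:

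- Some nontrivial combination of the rows has weight below $t_0$.
- Some nonzero word of weight below $t_0$ is orthogonal to $\mathcal C$.

Their total probability is at most $3\cdot2^{-0.21d}<1$. Fix a matrix for which neither occurs, and regard $\mathcal C$ and $\mathcal C+z$ as subsets of $\{\pm1\}^d$. Each has at most $k$ points. Any two points of their union differ in at least $t_0$ coordinates. Every monomial of degree below $t_0$ has the same average on the two sets.

**The mixtures.** Put $\theta=10\varepsilon$. For $x\in\{\pm1\}^d$, define a distribution on $\{1,\dots,d\}\times\{\pm1\}$ by
$$\mu_x(i,s)=\frac{1+\theta sx_i}{2d}.$$
Let $\nu$ and $\nu'$ be the uniform mixtures over $\mathcal C$ and $\mathcal C+z$. Any two of the components involved are at $\ell_1$ distance at least $2\theta t_0/d\ge\varepsilon$. Hence $W_1(\nu,\nu')\ge\varepsilon$.

**Distance between the batch laws.** Relative to the uniform law, a batch $((i_t,s_t))_{t\le m}$ from $\mu_x$ has density
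$$\prod_{t\le m}(1+\theta s_tx_{i_t})=\sum_{S\subseteq\{1,\dots,m\}}\theta^{|S|}\prod_{t\in S}s_tx_{i_t}.$$
Average over each coset and subtract. The terms with $|S|<t_0$ cancel. The remaining terms are orthogonal under the uniform law, and each is bounded by $2\theta^{|S|}$. Since $em\theta^2/t_0\le3000\kappa\le1/2$, the total variation distance between the two batch laws satisfies
$$\mathrm{TV}^2\le\sum_{t\ge t_0}\binom mt\theta^{2t}\le\sum_{t\ge t_0}\Big(\frac{em\theta^2}{t_0}\Big)^t\le2(3000\kappa)^{t_0}.$$
Thus $\mathrm{TV}\le2k^{-\frac1{20}\log(1/(3000\kappa))}$.

An estimator as in the theorem distinguishes $\nu$ from $\nu'$ with probability $2/3$. If it uses $n$ batches, then $n\cdot\mathrm{TV}\ge1/3$, which gives the stated bound. □
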